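\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{A thin K\"ahler group that contains\\ a lattice of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact K\"ahler fivefold of non-positive curvature whose
fundamental group is a discrete Zariski dense subgroup of infinite
covolume in $SU(2,5)$ and contains a cocompact lattice of $SO(2,4)$.
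\end{abstract}
AMS classification: 14D07, 22E40, 32Q05.

\section{Introduction}

This paper concerns the curves of genus $2$
\begin{equation}\label{curves}
y^2=x^5-5\alpha x^3+5\alpha^2x-2b,\qquad \alpha^5=a^5\ell e^2,
\end{equation}
where $a,\ell,e$ are linear forms and $b$ is a quartic form on $\PP^1$.
They sweep out a surface, and these surfaces have five moduli. We show
(Theorem \ref{main}) that a compactification of the moduli space has a
finite cover $M$ which is a smooth projective fivefold with a real
analytic K\"ahler metric of non-positive sectional curvature. It contains
a totally geodesic divisor uniformized by the $4$-dimensional domain of
type IV, which has rank $2$, and another uniformized by the $4$-ball.
Monodromy embeds $\pi_1(M)$ in a cocompact lattice of $SU(2,5)$. The image
is \emph{thin}, that is, Zariski dense and of infinite index, and it meets
$SO(2,4)$ in a cocompact lattice.

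Nori asked when a discrete Zariski dense subgroup $\Gamma$ of a semisimple
Lie group is forced to be a lattice by containing a cocompact lattice of
a smaller subgroup (see \cite{CV}). Chatterji and Venkataramana \cite{CV}
gave a positive answer for various pairs of groups of higher rank, and
used free products to give a negative one in rank one. Danciger,
Gu\'eritaud and Kassel \cite{DGK} found counterexamples in $PGL_n(\R)$
where the smaller group has higher rank. Theirs too are free products,
and every counterexample that we know of comes from such a combination of
smaller groups. This leaves open whether a lattice of higher rank forces
$\Gamma$ to be a lattice when $\Gamma$ is, for instance, the fundamental
group of a closed aspherical manifold. We show that it does not, even when
the manifold is projective and the two Lie groups are simple of the same
real rank.

The same example settles an existence problem in K\"ahler geometry.
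Mostow and Siu \cite{MS} found a compact K\"ahler surface of negative
curvature that is not a ball quotient. The later examples of negative or
non-positive curvature in \cite{Zh}, \cite{Der} and \cite{ST} are, like
theirs, branched over geometries modelled on balls or on products of
balls. In higher rank there is Mok's rigidity theorem for K\"ahler metrics
of non-positive curvature \cite{Mok}, and the ramified coverings of
\cite{FS} come only with Riemannian metrics. As far as we know, $M$ is the
first compact K\"ahler manifold of non-positive sectional curvature that
contains a locally irreducible, locally symmetric, totally geodesic
submanifold of higher rank and is not, up to finite covers, a product or
locally symmetric. We have one example, not an infinite series.

The construction follows Deligne and Mostow \cite{DM}, except that the
Hodge numbers are $(1,5,1)$, so that the periods sweep out a hypersurface
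in $\PP^6$ rather than a ball. The idea of proving that a period map is
unramified by computing the class of its Jacobian is taken from Deroin and
March\'e \cite{DMa}. The hypersurface is spacelike, and we bound its second
fundamental form by the maximum principle, as Ishihara \cite{I} does for
maximal spacelike submanifolds. Over curves, Filip \cite{F} has used
gradient flows of Hodge norms to obtain thin monodromy from a nowhere
vanishing Higgs field. The use of a complex reflection to control the
Zariski closure comes from \cite{Del}, 4.4, and \cite{CT}.

We shall use the following facts about a polarized complex variation of
Hodge structure (VHS). We write $\langle\ ,\ \rangle$ for its flat
Hermitian form, $|\ |$ for its Hodge norm and $\nabla=D+\theta+\theta^*$
for its connection, where $D$ is the Chern connection of the Hodge
bundles and $\theta$ is the Higgs field.
\begin{itemize}
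\item[(H1)] The curvature of a Hodge bundle, evaluated on a vector $s$ in
the direction $u$, is $|\theta_us|^2-|\theta_u^*s|^2$. Over a compact
K\"ahler base the Hodge components of a flat section are flat \cite{G}.
\item[(H2)] If the VHS is a direct factor of an integral one on the
complement of a normal crossing divisor, then its local monodromies are
quasi-unipotent. If they are trivial then the VHS extends across the
divisor \cite{G}, \cite{Sch}.
\item[(H3)] If $V$ is such a VHS, of types $(1,0)$ and $(0,1)$, on a
punctured curve $j:C^0\to C$, then $H^1(C,j_*V)$ is a polarized Hodge
structure of weight $2$. Its $(2,0)$-part is the space of square
integrable holomorphic $1$-forms on $C^0$ with values in $F^1V$ \cite{Zu}.
In a topologically locally trivial family these groups form a polarized
VHS \cite{Sa}.
\end{itemize}
Throughout, $\zeta=e^{2\pi i/5}$ and $\mathcal O=\Z[\zeta]$.

\section{Pencils of curves of genus two}

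At first regard $\alpha$ and $b$ as numbers. The curve (\ref{curves}) is
smooth if $b^2\ne\alpha^5$ and has two nodes if $b^2=\alpha^5\ne0$. For
$\alpha\neq0$ the substitution $x=z+\alpha/z$ makes it a quotient of
$y^2=z^5+\alpha^5z^{-5}-2b$, on which $\zeta$ acts. So $\zeta+\zeta^{-1}$
acts on its cohomology, with eigenforms $\eta_1=dx/y$ and $\eta_2=x\,dx/y$
\cite{TTV}. The eigenspaces are Galois conjugate real VHS $U_1,U_2$ of
rank $2$ on $\{b^2\ne\alpha^5\}$, and $\eta_i$ generates $F^1U_i$. The
monodromy around $b^2=\alpha^5$ is a transvection.

The substitution $(\alpha,b)\mapsto(\lambda^4\alpha,\lambda^{10}b)$
multiplies the periods of $\eta_1$ by $\lambda^{-3}$ and those of $\eta_2$
by $\lambda^{-1}$. Put $P=|\alpha|^5+|b|^2$. On the compact set $P=1$ the
curves have at worst nodes, so that
\begin{equation}\label{estimate}
C^{-1}P^{-3/10}\le|\eta_1|^2\le
CP^{-3/10}\left(1+\log\frac{P}{|b^2-\alpha^5|}\right)
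\end{equation}
for some constant $C$. The automorphism
$(x,\alpha)\mapsto(\zeta x,\zeta^2\alpha)$ multiplies $\eta_1$ by $\zeta$
and acts on $U_1$ at $\alpha=0$ with eigenvalues $\zeta^{\pm1}$. So, near a
point where $\alpha=0$ and $b\ne0$, the periods of $\eta_1$ on a basis of
eigencycles have the form
\begin{equation}\label{local}
g_0(\alpha^5,b),\qquad \alpha\, g_1(\alpha^5,b),
\end{equation}
with $g_0,g_1$ holomorphic.

Now let $W\subset\C^{11}$ be the set of quadruples $w=(a,\ell,e,b)$ of
forms in $t=(t_0,t_1)$ such that $\ell\ne0$, $e\ne0$ and $(a,b)\ne0$. Put
$$A=a^5\ell e^2,\qquad\Delta=b^2-A,$$
and let $W^0$ be the open set where $\ell e\Delta$ has ten distinct roots.
Over the set of pairs $(w,t)$ where $\ell e\Delta\ne0$, take the
$\mu_5^2$-cover given by $r^5=\ell(t)$ and $s^5=e(t)$, and on it the family
(\ref{curves}) with $\alpha=ars^2$. An element $(\zeta_1,\zeta_2)$ of
$\mu_5^2$ acts on this family by multiplying $r,s,x$ by
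$\zeta_1,\zeta_2,\zeta_1^3\zeta_2$. Let $V$ be the eigenspace with
character $\chi=\zeta_1^2\zeta_2^{-2}$ in the direct image of
$U_1\otimes\C$. It has rank $2$ and is defined over $\mathcal O$. Writing
$dt=t_0dt_1-t_1dt_0$, the forms
$$\omega=r^{-1}s^{-3}\eta_1\,dt,\qquad \omega'=s^{-4}\eta_1\,dt$$
take values in $F^1V$ and $F^1\overline V$ respectively. Both are
invariant under
$(t,r,s,x,y)\mapsto(c^5t,cr,cs,c^4x,c^{10}y)$, and $\chi$ is trivial on
the diagonal $\mu_5$. So $V$, $\omega$ and $\omega'$ descend from
$t\in\C^2-\{0\}$ to $t\in\PP^1$.

Let $H$ be the VHS on $W^0$ whose fibre is $H^1(\PP^1,j_*V)$, and
$H_{\mathcal O}$ its $\mathcal O$-lattice. Let $\sigma$ be the automorphism
$\zeta\mapsto\zeta^2$ of $\mathcal O$.

\begin{lemma}\label{hodge}
The Hodge numbers of $H$ are $(1,5,1)$, and $F^2H$ and $F^2\overline H$
are generated by $\omega$ and $\omega'$. The conjugate $H^\sigma$ is purely
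of type $(1,1)$.
\end{lemma}
\begin{proof}
By (\ref{local}), the exponents of the periods of $\omega$ are, modulo
$\Z$, equal to $-1/5,0$ at the root of $\ell$ and $-3/5,-1/5$ at the root
of $e$. So the local invariants of $V$ have codimension $1$ at the nine
roots of $\ell\Delta$ and vanish at the root of $e$. Hence $H^0=H^2=0$ and
$H$ has rank $9+2-4=7$.

The form $\omega$ is square integrable and has no zeroes, and its
pointwise norm is bounded below at the punctures. So a square integrable
multiple of it is a constant multiple. The same holds for $\omega'$.

The conjugate $V^\sigma$ and its complex conjugate are the
$\chi^{\pm2}$-eigenspaces in the direct image of $U_2\otimes\C$. A square
integrable form with values in $F^1$ of either is
$Q(t)r^{-i}s^{-j}\eta_2\,dt$, where $(i,j)$ is $(2,1)$ or $(0,3)$ and $Q$ is
a homogeneous polynomial. Its degree in $t$ is $\deg Q-3/5-2/5+2$, which
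must vanish. So $Q=0$. Now apply (H3).
\end{proof}

Write $L=F^2H$, $E=H^{1,1}$ and $L'=F^2\overline H$, so that
$H^{0,2}=L'^{-1}$. We take $\langle\ ,\ \rangle$ to be negative on $E$; its
signature is then $(2,5)$. Since its conjugate by $\sigma$ is definite,
every element of $U(H_{\mathcal O})$ is semisimple, and the principal
congruence subgroup $\Lambda$ of level $3$ is a torsion-free cocompact
lattice in $SU(2,5)$ \cite{BHC}. (A unit of $\mathcal O$ of modulus $1$ is
a root of unity, so that the determinant is trivial on $\Lambda$.)

Let $T=(\C^*)^3$ act on $W$ by
$$(a,\ell,e,b)\mapsto
(\lambda^4\mu^{-1}\nu^{-2}a,\ \mu^5\ell,\ \nu^5e,\ \lambda^{10}b).$$
This lifts to the curves, by
$(r,s,x,y)\mapsto(\mu r,\nu s,\lambda^2x,\lambda^5y)$. So $H$ is
equivariant for the connected group $G=SL_2\times T$. We record
$T$-weights as triples, in such a way that $\ell,e,b$ have weights
$(1,0,0)$, $(0,1,0)$, $(0,0,1)$. Then $a$ has weight $(-1/5,-2/5,2/5)$,
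$\omega'$ has weight $-(0,4/5,3/10)$ and $\omega$ has weight $-h$, where
$$h=(1/5,\ 3/5,\ 3/10).$$
For $p\in\PP^1$ put
$$k(p)=\min(\ord_pA,\ 2\ord_pb),\qquad
m(p)=\tfrac15\ord_p\ell+\tfrac35\ord_pe+\tfrac3{20}k(p).$$
Let $W^s$ be the set where $m(p)<1$ for all $p$. It contains $W^0$.

\begin{lemma}\label{git}
$G$ acts on $W^s$ with finite stabilizers. The geometric quotient $X$ is a
projective fivefold on which $h$ defines an ample class. At each point of
$W^s$ the form $\Delta$ is non-zero, and if $b$ and $e$ have a common root
$p$ then $\ell(p)\ne0$ and $k(p)=2$.
\end{lemma}
\begin{proof}
The variety $W/T$ is finite over $\PP^1\times\PP^1\times\PP(2^9,1^5)$, by
means of $(\ell,e,(A,b))$, and $h$ is the pull-back of an ample class. The
Hilbert--Mumford criterion \cite{GIT} says that $w$ is stable (semistable)
for $SL_2$ exactly when
$$\tfrac15(2\ord_p\ell-1)+\tfrac35(2\ord_pe-1)+\tfrac3{10}(k(p)-4)
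=2(m(p)-1)$$
is negative (non-positive) for all $p$. Since
$20m(p)\equiv\ord_p\ell\not\equiv2\pmod3$, we never have $m(p)=1$. So
semistable points are stable, which proves the first two assertions.

If $\Delta=0$ then $a$ is proportional to $\ell$, and $m\ge11/10$ at their
root. At a common root of $b$ and $e$ we have $k\ge2$, and $m<1$ gives the
rest.
\end{proof}

Put $R=\Res(e,b)$ and $S=\Res(\ell,e)$. Their weights are $(0,4,1)$ and
$(1,1,0)$. By the lemma they have no common zero in $W^s$; each of them
does have zeroes there.

\begin{lemma}\label{norms}
Near each point $w_0$ of $W^s$ the functions $|\omega|$ and
$|R|^{1/10}|\omega'|$ on $W^0$ are bounded above and away from zero.
\end{lemma}
\begin{proof}
Up to a constant, $|\omega|^2$ is the integral over $\PP^1$ of
$|\ell|^{-2/5}|e|^{-6/5}|\eta_1|^2$, where $t$ is taken of unit length. The
lower bound follows from (\ref{estimate}). For the upper bound, work near
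a point $p$, and bound $P$ from below by whichever of $|A|$ and $|b|^2$
vanishes to order $k(p)$ when $w=w_0$. Bound the logarithm by a small
negative power of $|\Delta|$. For $w$ near $w_0$ the integrand is then at
most $C\prod|t-p_i|^{-2\mu_i}$ in a local coordinate $t$, where the $p_i$
depend on $w$ and the $\mu_i>0$ are fixed with $\sum\mu_i<1$. By H\"older's
inequality the integral of this is bounded independently of the $p_i$.

For $\omega'$ the integrand is $|e|^{-8/5}|\eta_1|^2$, and $m$ is replaced
by $m'=\frac45\ord e+\frac3{20}k$. Stability gives $k\le6$, so that $m'<1$
everywhere if $R(w_0)\ne0$. The same argument then applies.

Suppose that $R(w_0)=0$. By using $G$ we can assume that $e=t_0$. In the
affine coordinate $t=t_1/t_0$ the polynomial $A$ has degree at most $6$,
and $R$ is the leading coefficient of $b$. Put
$$\widetilde A(u)=R^6A(u/R),\qquad\widetilde b(u)=R^3b(u/R).$$
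By homogeneity, the integral attached to $(\widetilde A,\widetilde b)$ is
$|R|^{2-9/5}|\omega'|^2$. As $w\to w_0$ this pair tends to
$(cu^6,\ u^3(u+c'))$, and $(c,c')\ne0$ because $k=2$ at the root of $e$.
The limit has non-zero $\Delta$ and satisfies $m'<1$ everywhere. So this
integral is bounded above and below.
\end{proof}

Let $\epsilon$ be a parameter transverse to $\Res(a,b)=0$ at a general
point. Then two roots of $\Delta$ are at a distance of order
$|\epsilon|^{5/2}$. For $R=0$ the distance is of order $|\epsilon|$. So
$$\Disc(\Delta)=\Res(a,b)^5R^2\,\delta$$
for an $SL_2$-invariant polynomial $\delta$, whose weight is
$$(0,0,28)-(-4,-8,13)-(0,8,2)=(4,0,13).$$

\begin{lemma}\label{orders}
Let $Z$ be a prime divisor in $W^s$. The local monodromy of $H$ around $Z$
has finite order $n$, and $\delta^{1/2}R^{9/10}S^{4/5}$ vanishes along $Z$
to order at least $1-1/n$. Moreover $n\mid5$ if $Z$ is $S=0$, and
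$n\mid10$ if $Z$ is $R=0$.
\end{lemma}
\begin{proof}
The local monodromy is quasi-unipotent and semisimple, so its order is
finite and is determined by its eigenvalues. There is nothing to prove if
$Z$ meets $W^0$, or is a multiple component of $\delta=0$ other than the
four resultant divisors below.

In the remaining cases take a transverse parameter $\epsilon$ at a general
point of $Z$. As $\epsilon\to0$ just one cluster of roots of $\ell e\Delta$
coalesces, say at the centre $t=0$ of a small disc $B$. In the exact
sequence
$$H^1_c(\PP^1-\overline B,j_*V)\to H^1(\PP^1,j_*V)\to H^1(B,j_*V)$$
the monodromy acts trivially on the first term. The last term is contained
in $H^1(B^0,V)$, where $B^0$ is the complement of the cluster in $B$.
\begin{enumerate}
\item $\Res(a,b)=0$. The cluster consists of two roots of $\Delta$. When
$\epsilon=0$ both $\alpha$ and $b$ vanish simply at $t=0$. By homogeneity
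and (\ref{local}) the exponents around $\partial B$ are then $\pm3/10$. So
$V$ has no invariants on $B^0$, and $H^1(B,j_*V)$ has dimension $1+1-2=0$.
Hence $n=1$.
\item $\Res(\ell,b)=0$. The cluster consists of the root of $\ell$ and one
root of $\Delta$. The invariant line at the second is isotropic. That at
the first is not, since the monodromy there has finite order. Again there
are no invariants on $B^0$, and $n=1$.
\item $S=0$ or $R=0$. The cluster traces out two or three smooth branches
in the $(t,\epsilon)$-plane, transverse to each other and to $\epsilon=0$.
Blowing up the origin shows that the eigenvalues on $H^1(B^0,V)$ are, up to
inversion, eigenvalues of the monodromy of $V$ around the exceptional
curve. By (\ref{local}) the exponents there are $-4/5,-1/5$ when $S=0$, so
that $n\mid5$. When $R=0$ the orders of $\alpha,b,e$ along the exceptional
curve are $2/5,1,1$. By homogeneity both exponents are $-3/10-3/5$, so
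that $n\mid10$.
\item $Z$ is any other simple component of $\delta=0$. Then two roots of
$\Delta$ are exchanged by a half twist, near a point where $A\ne0$. There
$V$ is an extension of constant local systems, so that the eigenvalues on
$H^1(B^0,V)$ are $\pm1$. Hence $n\mid2$.\qedhere
\end{enumerate}
\end{proof}

\section{The fivefold}

Take a connected component of the cover of $W^0$ that trivializes
$H_{\mathcal O}/3$, and let $W'$ be the normalization of $W^s$ in it. The
action of $G$ lifts to $W'$ and commutes with the Galois group. Define
$$M=W'/G.$$
This is a normal projective fivefold, finite over $X$. Let $\mathcal D$
denote the period domain of $H$.

\begin{proposition}\label{extend}
The period map extends to a holomorphic map
$M\to\Lambda\backslash\mathcal D$, so that $H$ extends to $M$. The sections
$\omega$ and $R\,\omega'^{10}$ generate $L$ and $L'^{10}$ everywhere on
$W'$, and $L$ is ample on $M$.
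\end{proposition}
\begin{proof}
Take a projective resolution $W''\to W'$ with normal crossing boundary.
The local monodromies have finite order and lie in $\Lambda$, so are
trivial, and the VHS extends to $W''$ by (H2). By Lemma \ref{norms},
$\omega$ and $R\,\omega'^{10}$ extend to nowhere vanishing sections. So $L$
and $L'$ have degree zero on every complete curve in $W''$. By (H1) their
curvatures are the squared norms of the two components $L\to E$ and
$E\to L'^{-1}$ of $\theta$. So the period map is constant on such curves,
and therefore on the fibres of $W''\to W'$, which are connected. It
descends to the normal variety $W'$, and then to $M$ because $G$ is
connected.

If $Q$ is an $SL_2$-invariant polynomial of weight $dh$ then $Q\omega^d$ is
an invariant section of $L^d$. So a power of $L$ is the pull-back of an
ample bundle on $X$.
\end{proof}

Let $\kappa$ and $\kappa'$ be the curvature forms of $L$ and $L'$. Let $f$
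be the map to $\PP(H)=\PP^6$ that is defined, locally on $M$, by the line
$L$. Its derivative is the first component of $\theta$, and $\kappa$ is the
squared norm of this derivative.

\begin{lemma}\label{finite}
The fibres of $f$ are discrete.
\end{lemma}
\begin{proof}
The points that are not isolated in their fibres form a closed analytic
subset of $M$. If it had a component $Z$, of dimension $d$, then $f|_Z$
would have rank less than $d$. So $\int_Z\kappa^d=0$, whereas $L$ is ample.
\end{proof}

On the smooth locus of $W'$ the Higgs field gives a map
$T_{W'}/\operatorname{Lie}(G)\to\Hom(L,E)$ between bundles of rank $5$.
Since $\det H$ is trivial, its determinant $J$ is a $G$-invariant section
of $K_{W'}\otimes L^{-6}\otimes L'$.

\begin{lemma}\label{jacobian}
$J$ has no zeroes. The ramification indices of $W'\to W^s$ over $S=0$ and
$R=0$ are $5$ and $10$.
\end{lemma}
\begin{proof}
Let $dw$ be the standard volume form on $\C^{11}$, of weight
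$(8/5,6/5,29/5)$. Compare $J$ with the multi-valued section
$$\tau=\frac{dw}{\delta^{1/2}R^{9/10}S^{4/5}}\otimes\omega^{-6}\otimes
R^{1/10}\omega',$$
whose tenth power is single-valued. Its weight is
\begin{multline*}
\left(\tfrac85,\tfrac65,\tfrac{29}5\right)-\left(2,0,\tfrac{13}2\right)
-\left(0,\tfrac{18}5,\tfrac9{10}\right)-\left(\tfrac45,\tfrac45,0\right)\\
+\left(\tfrac65,\tfrac{18}5,\tfrac95\right)-\left(0,\tfrac25,\tfrac15\right)
=(0,0,0).
\end{multline*}
Along a divisor in $W'$ with ramification index $n$, the form $dw$
vanishes to order $n-1$. Since $n$ divides the order of the local
monodromy, Lemma \ref{orders} shows that the denominator of $\tau$ vanishes
to order at least $n-1$. By Proposition \ref{extend}, then, $\tau$ has no
zeroes. So $(J/\tau)^{10}$ is a holomorphic function on the compact
variety $M$ and is constant. It is non-zero by Lemma \ref{finite}.
Therefore $J$ has no zeroes and $\tau$ has no poles. The latter forces
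$n\ge5$ over $S=0$ and $n\ge10$ over $R=0$.
\end{proof}

\begin{theorem}\label{smooth}
$M$ is smooth, and $\theta:T_M\to\Hom(L,E)$ is an isomorphism. In
particular, $\kappa$ is a real analytic K\"ahler metric.
\end{theorem}
\begin{proof}
Take $z\in W'$ and a smooth slice, transverse to the $G$-orbit, through
its image in $W^s$. Let $\Sigma$ be the germ at $z$ of the preimage of this
slice. Locally $W'$ is $G\times\Sigma$, so $\Sigma$ is normal, and
$\Sigma\to M$ is finite and open. In the affine chart $\Hom(L_z,L_z^\perp)$
of $\PP^6$, compose $f$ with the projection to $\Hom(L_z,E_z)=\C^5$. This
gives a map $\pi:\Sigma\to\C^5$.

Suppose that $\pi^{-1}(0)$ contains a curve. Along it, $L$ stays in the
positive definite plane $L_z\oplus H^{0,2}_z$. But the derivative of a
section of $L$ lies in $L\oplus E$, and $E$ is negative definite. So $f$ is
constant on the curve, contrary to Lemma \ref{finite}. Hence $\pi$ is
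finite.

At a smooth point $z'$ of $\Sigma$, Lemma \ref{jacobian} shows that $f$ is
an immersion with tangent space $\PP(L_{z'}\oplus E_{z'})$. This is close
to $\PP(L_z\oplus E_z)$, so that $\pi$ is unramified at $z'$. Thus $\pi$ is
a connected unramified covering over the complement of a set of
codimension at least $2$ in a ball. That complement is simply connected,
so $\pi$ is an isomorphism. Since $\pi$ factors through $M$, the map
$\Sigma\to M$ is an isomorphism of germs, and the derivative of $\pi$ at
$z$ is $\theta$.
\end{proof}

\section{Curvature and monodromy}

Put $N=\Hom(L,H^{0,2})$ and let $q(u,v)=\theta_u\theta_v$. This is a
holomorphic symmetric bilinear form on $T_M$ with values in $N$, and
$\kappa'(u,\bar u)=|q(u,\cdot)|^2$. By (H1) and Theorem \ref{smooth}, the
curvature of $N$ in the direction $u$ is $-|u|^2-|q(u,\cdot)|^2$. Likewise,
in unitary frames, the curvature tensor of $\kappa$ is
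\begin{equation}\label{curvature}
\mathcal R_{i\bar jk\bar l}=-\delta_{ij}\delta_{kl}-\delta_{il}\delta_{kj}
+q_{ik}\overline{q_{jl}}.
\end{equation}
At each point there are unitary frames in which $q$ is diagonal with
entries $s_i\ge0$.

\begin{lemma}\label{bound}
Every $s_i$ is at most $1$. Consequently $\kappa'\le\kappa$, and the
sectional curvature of $\kappa$ is non-positive.
\end{lemma}
\begin{proof}
Let $s$ be the maximum of the $s_i$ over $M$; we can assume that $s>0$. It
is attained at a point $z$ by a unit vector $u$ with
$|q(u,u)|=|q(u,\cdot)|=s$. Extend $u$ to a local holomorphic vector field
whose covariant derivative vanishes at $z$. The function
$\log|q(u,u)|^2-2\log|u|^2$ has a maximum at $z$. Applying
$\partial_u\partial_{\bar u}$ to it gives
$$0\ge(1+s^2)-2(2-s^2)=3(s^2-1).$$

The sectional curvature of the real plane determined by $u,v\in T_M$ is a
positive multiple of $\sum\mathcal R_{i\bar jk\bar l}\xi_{ij}\xi_{kl}$,
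where $\xi$ is the Hermitian matrix
$\sqrt{-1}(u_i\bar v_j-v_i\bar u_j)$. By (\ref{curvature}) this sum is
$$-(\operatorname{tr}\xi)^2-\sum|\xi_{ij}|^2+\sum s_is_j\xi_{ij}^2\le0.
\qedhere$$
\end{proof}

So the universal cover $\widetilde M$ is diffeomorphic to $\R^{10}$. Let
$\rho:\pi_1(M)\to\Lambda$ be the monodromy representation and $\Gamma$ its
image.

\begin{proposition}\label{faithful}
The map $f:\widetilde M\to\PP^6$ is injective, and so $\rho$ is faithful.
\end{proposition}
\begin{proof}
Fix $z_0\in\widetilde M$, and let $\xi$ be a flat section whose value at
$z_0$ is a unit vector in $L$. Write $\xi_0,\xi_1,\xi_2$ for its components
in $L,E,H^{0,2}$ and put $\phi=|\xi_0|^2$. This function depends only on
$f$. Since $\langle\xi,\xi\rangle=1$,
$$\phi=1+|\xi_1|^2-|\xi_2|^2.$$
At $z_0$ the component $\xi_2$ vanishes to second order, while the
derivative of $\xi_1$ is an isomorphism by Theorem \ref{smooth}. So $z_0$ is
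a non-degenerate minimum of $\phi$. For small $\epsilon>0$, the component
$B$ of $\{\phi\le1+\epsilon\}$ through $z_0$ is a closed ball, and
$\phi>1$ on $B-\{z_0\}$.

Theorem \ref{smooth} also gives $|\partial\phi|=|\xi_0||\xi_1|$, which is
at least $\sqrt\epsilon$ wherever $\phi\ge1+\epsilon$. On that set the
vector field $\operatorname{grad}\phi/|\operatorname{grad}\phi|^2$ is
therefore bounded. As $\widetilde M$ is complete, its forward flow exists
for all time, and raises $\phi$ at unit speed. The union of $B$ and the
forward orbit of $\partial B$ is open. It is also closed, because it meets
each set $\{\phi\le c\}$ in a compact set. So it is all of $\widetilde M$,
and $\phi(z)>\phi(z_0)$ for every $z\ne z_0$.
\end{proof}

Let $M_1$ and $M_2$ be irreducible divisors in $M$ lying over $S=0$ and
$R=0$. By Lemma \ref{jacobian} and the proof of Theorem \ref{smooth}, they
are components of the fixed loci of Galois automorphisms $\gamma_1$ and
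$\gamma_2$, which act on their normal bundles with orders $5$ and $10$.
These automorphisms act on $H_{\mathcal O}$ and preserve the VHS. So they
are isometries, and $M_1,M_2$ are smooth and totally geodesic.

Near $M_1$ the invariant sections $\omega,\omega'$ generate $L,L'$, so that
$\gamma_1$ acts trivially on both bundles along $M_1$. It follows that
$\gamma_1$ acts on $H|_{M_1}$ as a complex reflection of order $5$. Write
$$H|_{M_1}=H_0\oplus H_1$$
for its eigenspaces, where $H_0=L\oplus\theta(T_{M_1})L\oplus H^{0,2}$ is
the invariant part and $H_1$ is a line in $E$. They are flat and defined
over $\Q(\zeta)$. So an element of $\Lambda$ that preserves $H_1$ acts on it
by a unit of modulus $1$, which is a tenth root of unity.

\begin{proposition}\label{divisors}
\begin{enumerate}
\item $M_2$ is uniformized by the $4$-ball.
\item $M_1$ is uniformized by the $4$-dimensional domain of type IV. A
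subgroup of finite index in $\pi_1(M_1)$ acts trivially on $H_1$, and acts
on $H_0$ as a cocompact lattice in $SO(2,4)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Along $M_2$ the bundles $L,L'$ are generated by $\omega$ and
$R^{1/10}\omega'$, and $R^{1/10}$ is a transverse coordinate. So $\gamma_2$
acts non-trivially on $N$, and $q$ vanishes on $T_{M_2}\times T_{M_2}$. By
(\ref{curvature}) the holomorphic sectional curvature of $M_2$ is constant
and negative.

(2) Over $S=0$ the ratio $\ell/e$ is a nowhere zero function, and
$(\ell/e)^2\omega^{10}\otimes\omega'^{-10}$ is a nowhere zero section of
weight $0$. So $\kappa-\kappa'$ is exact on $M_1$. It is semi-positive by
Lemma \ref{bound}, so it vanishes on $M_1$. Invariance under $\gamma_1$
shows that $q(u,n)=0$ when $u$ is tangent and $n$ is normal to $M_1$.
Therefore $q$ restricts to an isometry
$T_{M_1}\to T_{M_1}^\vee\otimes N$.

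Define a symmetric bilinear form $\beta$ on $H_0$, with values in
$L\otimes H^{0,2}$, by
$$\beta(s,s')=s\otimes s',\qquad
\beta(\theta_us,\theta_vs)=-s\otimes\theta_u\theta_vs$$
for $s\in L$, $s'\in H^{0,2}$ and $u,v\in T_{M_1}$, all other pairs of Hodge
components being orthogonal. It is holomorphic on the Hodge bundles and is
given in unitary frames by a unitary matrix, so it is parallel for $D$. By
construction $\theta$ is skew for $\beta$, and then so is $\theta^*$. So
$\beta$ is flat. Here the bundle $L\otimes H^{0,2}$ is flat because
$\kappa=\kappa'$.

The antilinear map that relates $\beta$ to $\langle\ ,\ \rangle$ exchanges
$L$ and $H^{0,2}$ and is a real structure on $H_0$, of signature $(2,4)$.
Since $L$ is isotropic for $\beta$, the map $f$ takes the universal cover
of $M_1$ to a component of
$$\{[s]\in\PP(H_0):\beta(s,s)=0,\ \langle s,s\rangle>0\}.$$
This component is the domain of type IV. The map is a local isometry and
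its source is complete, so it is an isomorphism.

Finally, $\pi_1(M_1)$ acts on $H_1$, and so on $\det H_0$, by a character
of finite order. It multiplies $\beta$ by a character whose sixth power is
$(\det H_0)^2$. So a subgroup of finite index fixes $H_1$ pointwise and
lies in $SO(2,4)$, and it acts properly and cocompactly on the domain.
\end{proof}

\begin{proposition}\label{dense}
$\Gamma$ is Zariski dense in $SU(2,5)$.
\end{proposition}
\begin{proof}
Take a base point in $M_1$, and let $\g\subseteq\mathfrak{sl}_7(\C)$ be the
Lie algebra of the complex Zariski closure of $\Gamma$. By Proposition
\ref{divisors} and Borel's density theorem, $\g$ contains
$\mathfrak{so}(H_0)$. The reflection $\gamma_1$ normalizes $\Gamma$, and its
two non-trivial eigenspaces in $\mathfrak{sl}_7$ are $\Hom(H_1,H_0)$ and
$\Hom(H_0,H_1)$. Each is irreducible under $\mathfrak{so}(H_0)$, so it
either lies in $\g$ or meets $\g$ trivially. If both lie in $\g$ then
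$\g=\mathfrak{sl}_7$.

Otherwise a subgroup of finite index in $\Gamma$ preserves $H_1$ or $H_0$,
and hence both, as they are orthogonal complements. A smaller subgroup of
finite index fixes a generator $\xi$ of $H_1$. Then $\xi$ is a flat section
on a finite cover of $M$. It lies in $E$ at the base point, and so
everywhere, by (H1). Differentiating $\langle L,\xi\rangle=0$ shows that
$\xi$ is orthogonal to $\theta(T_M)L=E$. So $\xi=0$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
$M$ is a smooth projective fivefold with a real analytic K\"ahler metric of
non-positive sectional curvature. It has totally geodesic divisors $M_1$
and $M_2$, uniformized by the domain of type IV and by the ball. Its
fundamental group is isomorphic to a Zariski dense subgroup $\Gamma$ of
infinite index in a cocompact lattice of $SU(2,5)$, and $\Gamma$ meets
$SO(2,4)$ in a cocompact lattice.
\end{theorem}
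\begin{proof}
Only the index remains. The cohomological dimension of $\Gamma$ is $10$.
That of $\Lambda$ is $20$, the real dimension of the symmetric space of
$SU(2,5)$.
\end{proof}

\begin{corollary}
Nori's question has a negative answer for the pair
$SO(2,4)\subset SU(2,5)$, even among fundamental groups of aspherical
projective manifolds. No subgroup of finite index in $\Gamma$ is a
non-trivial free product, or splits over a subgroup of cohomological
dimension at most $8$.
\end{corollary}
\begin{proof}
The vertex groups of such a splitting have infinite index. They are
therefore fundamental groups of open aspherical $10$-manifolds, whose
$H^{10}$ vanishes. The Mayer--Vietoris sequence would then give
$H^{10}=0$ for a finite cover of $M$.
\end{proof}

\begin{corollary}
No finite cover of $M$ is homotopy equivalent to a locally symmetric
manifold or to a product of closed manifolds of positive dimension.
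\end{corollary}
\begin{proof}
Every subgroup of finite index in $\Gamma$ is Zariski dense in a simple
group. So it is not a product of two infinite groups and has no infinite
abelian normal subgroup. If it were the fundamental group of an aspherical
locally symmetric manifold $Y$, taken closed as $M$ is, it would therefore
be an irreducible cocompact lattice in a semisimple group. The rank would
be at least $2$, since $\pi_1(M_1)$ contains $\Z^2$. By Margulis'
superrigidity theorem \cite{Ma} that group would have $PU(2,5)$ as a
quotient. Then $Y$ would have dimension at least $20$, rather than $10$.
\end{proof}

\end{document}
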